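# Hecke and KLR Algebras on Surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Starting from the KLR algebras of any symmetrizable type, or from affine Hecke algebras, we attach a DG-category to every marked surface. These categories glue by tensor products over the KLR or Hecke category, and they carry faithful actions of mapping class groups in every genus. In the KLR case they categorify the action on distributions on the space of unipotent local systems. The DG-enhanced Hecke and KLR algebras appear as endomorphism algebras of a boundary arc, the floating dot being the path around the boundary.

## 1 Introduction

Crane and Frenkel [3] proposed to lift quantum topology by one dimension through a categorification of quantum groups. The KLR algebras of Khovanov–Lauda [12] and Rouquier [19] provide such a categorification. A basic test of the program is whether they give categories attached to surfaces, with gluing laws and mapping class group actions.

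Much is known in genus zero. Webster [21] constructed braid group actions on categorified tensor products. Naisse and Vaz [18] categorified Verma modules by adding an odd generator, the floating dot, to KLR algebras. Maksimau and Vaz [15] found the Hecke versions of these DG-enhanced algebras. Tensor products and braidings of categorified Verma modules for $\mathfrak{sl}_2$ are studied in [5, 8, 13].

In higher genus the model is bordered Heegaard Floer theory, which corresponds to $\mathfrak{gl}(1|1)$. It has faithful mapping class group actions [14] and gluing formulas [4, 16, 20]. Aganagic [1] describes a similar picture for other Lie algebras, based on string theory and on Fukaya categories of Coulomb branches (see also [2]). In that picture the strip categorifies half of the quantum group, and holes give Verma modules. A different construction for $\mathfrak{sl}_2$, using Khovanov homology, appears in [11]. We know of no earlier construction of mapping class group actions in positive genus from general KLR algebras.

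**Questions 1.1.**

(a) Do KLR and affine Hecke algebras define categories for surfaces of any genus, with gluing laws and mapping class group actions?

(b) Do the DG-enhanced algebras, and their relation between floating dots and crossings, come from such a theory?

We show that both answers are yes, over any field.

Let $\mathcal U$ be the monoidal category formed by the KLR algebras of a symmetrizable Cartan matrix, by the degenerate affine Hecke algebras, or by the affine $q$-Hecke algebras. Denote these algebras by $R(\nu)$, and let $\mathbf U$ be the derived category of $\mathcal U$. Let $\Sigma$ be a compact oriented surface with distinguished boundary intervals, called stops, and with a framing $\eta$. Precise definitions are in Section 4.1.

**Theorem 4.4.** *There is a DG-category $\mathcal C(\Sigma)=\bigoplus_\nu\mathcal C(\Sigma)_\nu$, with one action of $\mathbf U$ for each stop, defined up to a canonical isomorphism class of equivalences. Gluing two stops corresponds to tensoring over $\mathbf U$. The one-strand part is the topological Fukaya category of $\Sigma$, with scalars extended to the algebra of dots.*

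**Theorem 4.5.** *The mapping class group $\operatorname{Mod}(\Sigma)$ acts faithfully on the $2$-periodic version of $\mathcal C(\Sigma)$. The stabilizer of $\eta$ acts faithfully on $\mathcal C(\Sigma)$.*

Suppose that $\Sigma$ is connected, and let $r$ be the number of stops minus $\chi(\Sigma)$.

**Theorem 4.6.** *If there are at least two stops, $\mathcal C(\Sigma)$ has a semiorthogonal decomposition into the categories $D(R(\nu_1)\otimes\dots\otimes R(\nu_r))$. In the KLR case, its rational Grothendieck group contains equivariantly the space $U(\mathfrak n)^{\otimes r}$ of distributions on unipotent local systems on $\Sigma$.*

**Theorem 5.1.** *If a stop is alone on its boundary circle, the objects that it creates have as cohomological endomorphism algebra the DG-enhanced KLR or Hecke algebra, with zero differential.*

**Remark 1.2.** A group action means a homomorphism to the group of isomorphism classes of autoequivalences. We forget the internal grading of KLR algebras. We do not treat closed surfaces, and we prove no comparison with the categories of [1].

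The categories of polygons are built from diagrams with walls that strands can cross in one direction only. This combines the lax gluing of Manion–Rouquier [16] with Webster's red strands and standard modules [21]. The triangle is designed to play the role of the coproduct in Rouquier's program for tensor products of 2-representations; see [16, 17].

Two further facts allow the passage to higher genus. The category of a polygon is invariant under rotation, and its autoequivalences are detected on one strand. The compatibilities needed for a surface then reduce to the one-strand theory of Dyckerhoff–Kapranov [6] and Haiden–Katzarkov–Kontsevich [9].

### Plan of the paper

Section 2 introduces the categories with walls. Section 3 proves the gluing, rotation and rigidity statements for polygons. Section 4 contains the theorems on surfaces, and Section 5 recovers the DG-enhanced algebras.

## 2 Hecke and KLR categories with walls

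### 2.1 The category $\mathcal U$

Fix a field $\Bbbk$. The strict monoidal $\Bbbk$-linear category $\mathcal U$ is generated by a nonempty set $I$ of objects called *letters*, an algebra $\mathrm{Pol}$ of *dots* on each letter, and *crossings* $\tau\colon ij\to ji$. There are three versions.

- **KLR version.** The set $I$ indexes a symmetrizable generalized Cartan matrix and $\mathrm{Pol}=\Bbbk[x]$. Choose homogeneous polynomials $Q_{ij}(u,v)=Q_{ji}(v,u)$ as in [19], with $Q_{ii}=0$. The relations on $ij$ and $ijk$ are
$$\tau^2=Q_{ij}(x_1,x_2),\qquad x_1\tau-\tau x_2=\tau x_1-x_2\tau=\delta_{ij},$$
$$\tau_1\tau_2\tau_1-\tau_2\tau_1\tau_2=\delta_{ik}\frac{Q_{ij}(x_3,x_2)-Q_{ij}(x_1,x_2)}{x_3-x_1}.$$
- **Degenerate version.** There is one letter and $\mathrm{Pol}=\Bbbk[x]$. We impose $\tau^2=1$, $\tau x_1-x_2\tau=-1$ and the braid relation.
- **$q$-version.** There is one letter, $q\in\Bbbk^\times$ and $\mathrm{Pol}=\Bbbk[x^{\pm1}]$. We impose $(\tau-q)(\tau+1)=0$, $\tau x_1\tau=qx_2$ and the braid relation.

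Put $\kappa=q-1$ in the $q$-version and $\kappa=0$ otherwise. Then $Q=\tau^2-\kappa\tau$ is always a polynomial in the dots. The relations are preserved by the anti-monoidal involution $\sigma$ that fixes letters and dots and sends $\tau$ to $\kappa-\tau$.

A word $X$ has a length $\ell(X)$ and a weight in $\mathbb N[I]$. The algebra $R(\nu)$ is the endomorphism algebra of the sum of the words of weight $\nu$. We use the usual basis theorem [12, 19]: each morphism space is free over the dots, with one reduced diagram for each permutation taking the source to the target.

### 2.2 The category $\mathcal T$

**Definition 2.1.** The monoidal category $\mathcal T$ is obtained from $\mathcal U$ by adding an object $|$, the *wall*, and morphisms $\pi\colon i|\to|i$. We impose that dots and crossings slide through $\pi$.

Bold capitals denote words that may contain walls. A permutation of a word is *admissible* if, in each pair of symbols whose order it reverses, the symbol initially on the left is a letter.

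**Lemma 2.2.** *The space $\operatorname{Hom}(\mathbf Z,\mathbf X)$ is free over the dots. A basis is given by one reduced diagram for each admissible permutation taking $\mathbf Z$ to $\mathbf X$.*

*Proof.* A braid move in an admissible diagram involves at most one wall, initially on the right. It therefore holds modulo diagrams with fewer crossings. Dots slide modulo such diagrams too. Two strands that cross twice are both letters, so the quadratic relation applies to them. Induction on the number of crossings proves spanning. The functor $\mathcal T\to\mathcal U$ erasing the walls sends the proposed basis to part of a basis. ∎

We identify words with representable presheaves on $\mathcal T$, and extend concatenation to presheaves by colimits. Lemma 2.2 gives
$$(M_1\cdots M_k)(\mathbf Z)=\bigoplus M_1(\mathbf Z_1)\otimes\dots\otimes M_k(\mathbf Z_k).\tag{2.1}$$
The sum runs over the partitions of $\mathbf Z$ into subwords for which the unshuffle $\mathbf Z\to\mathbf Z_1\cdots\mathbf Z_k$ is admissible.

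For a word of letters $Y$, let $c_{Y,\mathbf X}\colon Y\mathbf X\to\mathbf XY$ be the diagram moving $Y$ across $\mathbf X$.

**Lemma 2.3.** *Let $g\colon Y\to Y'$ and $f\colon\mathbf X\to\mathbf X'$. Assume that $Y=Y'=i$, or that $Y=ij$, $g=\tau$ and $f=1$. Then*
$$c_{Y',\mathbf X'}(g\otimes f)-(f\otimes g)c_{Y,\mathbf X}$$
*is a sum of morphisms $(e\otimes1_{Y'})(1_i\otimes e')$, where the source of $e$ begins with $i$.*

*Proof.* For $Y=i$, such sums are stable under composition with $g\otimes f$ below and $f\otimes g$ above. So in both cases it suffices to slide a single generator through $c$. Moves involving a wall produce no error.

Every other error term is obtained by replacing one crossing, or a triangle of three crossings, by dots. In the resulting diagram the leftmost strand crosses an initial segment of $\mathbf X$ and then ends in $\mathbf X'$. Its crossings with that segment can be moved to the top by the interchange law. This gives the stated factorization. ∎

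### 2.3 Substitution

A word is *proper* if it is empty or begins with a wall. Let $\mathcal A_n$ be the category of presheaves supported on proper words with $n$ walls. A nonzero morphism with proper source has proper target. Thus $\mathcal A_n$ is the category of presheaves on these words, and we denote its representable objects by $P(\mathbf X)$.

**Definition 2.4.** A presheaf $N$ on $\mathcal T$ is *lax central* if it is equipped with maps $c\colon i\cdot N\to N\cdot i$ through which dots and crossings slide.

Given lax central $N_1,\dots,N_k$, the presentation of $\mathcal T$ gives a functor
$$X_0|X_1\cdots|X_k\longmapsto X_0\cdot N_1\cdot X_1\cdots N_k\cdot X_k,\qquad\pi\longmapsto c.$$
Extend it by colimits to presheaves $M$ with $k$ walls. It commutes with concatenation by letters on both sides, so it preserves lax central objects.

Iterated substitution is associative, through the evident isomorphisms on representables. Hence lax central objects form a nonsymmetric operad of categories, with unit $|=P(|)$. Write $M\circ_pN$ for substitution at the $p$th wall.

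**Lemma 2.5.** *Every $N\in\mathcal A_n$ has a unique lax central structure for which all maps $\mathbf X\to N$ intertwine $c_{i,\mathbf X}$ and $c$. It is natural in $N$.*

*Proof.* For $y\colon\mathbf X\to N$ we must have $c(1\otimes y)=(y\otimes1)c_{i,\mathbf X}$. The map $y\otimes1$ kills the error terms of Lemma 2.3, since $N$ vanishes on improper words. So the right-hand side is natural in $\mathbf X$ and defines $c$. Dots and crossings slide through $c$ for the same reason. ∎

**Proposition 2.6.** *The categories $\mathcal A_n$, $n\ge0$, form a suboperad. Its compositions are exact and commute with direct sums in each variable.*

*Proof.* Let $N\in\mathcal A_n$. Cut a word $\mathbf Z$ as $\mathbf Z'\mathbf Z''\mathbf Z'''$ just before its walls number $p$ and $p+n$, cutting at the end when the wall does not exist. We claim that, for every presheaf $M$,
$$(M\circ_pN)(\mathbf Z)=\bigoplus_{\mathbf Z''\to\mathbf VY}M(\mathbf Z'|Y\mathbf Z''')\otimes N(\mathbf V).\tag{2.2}$$
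Here $Y$ runs over the subwords of letters of $\mathbf Z''$, and $\mathbf V$ is the complementary subword. The map from right to left sends a pair of elements to the composite
$$\mathbf Z\to\mathbf Z'\mathbf VY\mathbf Z'''\to\mathbf Z'\cdot N\cdot Y\mathbf Z'''\to M\circ_pN.$$

Both sides commute with colimits in $M$, so take $M=\mathbf A|\mathbf B$ and expand both by (2.1). On the left, the subword assigned to $N$ must be proper. Admissibility then places it inside $\mathbf Z''$, and places the subword assigned to $\mathbf A$ inside $\mathbf Z'$. Both expansions are therefore indexed by the letters of $\mathbf Z'$ and $\mathbf Z''$ that are sent to $\mathbf B$. By Lemma 2.5, our map identifies corresponding summands. This proves (2.2).

Formula (2.2) gives exactness and compatibility with sums. It also shows that $M\circ_pN$ vanishes on improper words if $M$ does. Finally, $M\circ_pN$ is generated by the elements obtained by substituting elements of $N$ into elements of $M$. These intertwine the maps $c$, so its lax central structure is that of Lemma 2.5. ∎

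### 2.4 The actions on $\mathcal A_n$

The category $\mathcal A_1$ consists of presheaves on $\mathcal U$, and $P(|X)\circ_1P(|Y)=P(|YX)$. Thus $\mathcal A_n$ has $n+1$ commuting actions of $\mathcal U$:

- the left actions $M\mapsto M\circ_pP(|X)$ for $1\le p\le n$, called *inputs*;
- the right action $M\mapsto MX=P(|X)\circ_1M$, called the *output*.

The letter $i$ acts by $F_i^{(p)}$ and $F_i$, respectively. We put $F_i'=F_i^{(1)}$ and write $XM$ for the first input. After deleting the first wall, $F_i'$ and $F_i$ are left and right concatenation. Their right adjoints are
$$(E_i'M)(|\mathbf Z)=M(|i\mathbf Z),\qquad(E_iM)(\mathbf Z)=M(\mathbf Zi).$$
Since $P(|i)$ is the cokernel of $\pi\colon i|\to|i$, at a wall of number $p\ge2$ we have an exact sequence
$$0\to P(\mathbf Ai|\mathbf B)\xrightarrow{\pi}P(\mathbf A|i\mathbf B)\to F_i^{(p)}P(\mathbf A|\mathbf B)\to0.\tag{2.3}$$
Injectivity follows by erasing the walls.

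Put $\mathbf 1=P(|\cdots|)$. Acting on it by $X_1,\dots,X_n$ at the inputs gives the *standard object*
$$\Delta(X_1,\dots,X_n)\colon\quad|Z_1\cdots|Z_n\longmapsto\bigotimes_p\operatorname{Hom}_{\mathcal U}(Z_p,X_p).$$
Letters cross walls in one direction only. Hence each $P(\mathbf X)$ has a finite filtration by presheaves on $\mathcal U^{\otimes n}$, and these have resolutions by sums of standard objects.

For any action of $\mathcal U$, let $\hat\tau\colon F_jE_i\to E_iF_j$ be the mate of the crossing. Together with the dotted units of adjunction it defines
$$\beta\colon F_jE_i\oplus\delta_{ij}\,\mathrm{Id}\otimes\mathrm{Pol}\longrightarrow E_iF_j.$$
When we say that an adjoint commutes with a functor, we mean that the canonical mate is invertible.

Define $\iota,\jmath\colon\mathcal A_n\to\mathcal A_{n+1}$ by $\iota N=P(||)\circ_2N$ and $\jmath N=P(||)\circ_1N$. They are extension by zero along $\mathbf Z\mapsto|\mathbf Z$ and $\mathbf Z\mapsto\mathbf Z|$. The corresponding restrictions are
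$$\iota^L=-\circ_1P(\varnothing),\qquad\jmath^R=-\circ_{n+1}P(\varnothing).$$
We have $\iota^L\dashv\iota$ and $\jmath\dashv\jmath^R$, with $\iota^L\iota=\jmath^R\jmath=\mathrm{Id}$. Both restrictions are exact and commute with the output and the remaining inputs. Also $\iota^LF_i'=0$, $E_i'\iota=0$ and $E_i\jmath=0$.

**Lemma 2.7.** *The following hold on $\mathcal A_n$ for $n\ge2$.*

(a) *The map $\beta$ is invertible for the output and for the first input.*

(b) *The functor $E_i$ commutes with the first input, and $E_i'$ commutes with the other inputs.*

(c) *There is an exact sequence, compatible with the inputs $p\ge2$,*
$$0\to F_jE_i'\to E_i'F_j\to\delta_{ij}\,\mathrm{Id}\otimes\mathrm{Pol}\to0.$$

(d) *We have $\operatorname{RHom}(\iota N,F_jM)=0$ for all complexes $M$ and $N$.*

*Proof.* By (2.1), $(F_jM)(\mathbf Zi)$ is a sum over the letter sent to $j$. The last letter contributes $\delta_{ij}M(\mathbf Z)\otimes\mathrm{Pol}$, and the others contribute $(F_jE_iM)(\mathbf Z)$. The map $\beta$ is unitriangular for this decomposition. The first input is treated in the same way, which proves (a).

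In $(F_j'M)(\mathbf Zi)$ the last letter cannot be sent to $j$, because a wall intervenes. This proves the first half of (b). The second half follows from (2.2).

For (c), separate the summand of $(F_jM)(|i\mathbf Z)$ in which the first letter is sent to $j$. The others form $(F_jE_i'M)(|\mathbf Z)$. For $i=j$ the quotient is identified with $M(|\mathbf Z)\otimes\mathrm{Pol}$ through $c_{i,\mathbf Z}$. This identification is natural in $\mathbf Z$ by Lemma 2.3. It commutes with substitution by Lemma 2.5.

For (d), let $p\ge2$. By (2.3), the derived right adjoint $E_i^{(p)}$ of $F_i^{(p)}$ has values
$$(E_i^{(p)}M)(\mathbf A|\mathbf B)=\bigl[M(\mathbf A|i\mathbf B)\to M(\mathbf Ai|\mathbf B)\bigr].$$
Replace $M$ by $F_jM$ and split both terms according to the letter sent to $j$. The differential respects this splitting, because $c_{j,|i}(1\otimes\pi)=(\pi\otimes1)c_{j,i|}$.

On the summand belonging to the displayed letter $i$, the differential is the identity. The other summands form $F_jE_i^{(p)}M$. Their inclusion is the mate: the image of an unshuffle under $F_i^{(p)}$ lifts to (2.3) as the same unshuffle with $i$ inserted. Hence $E_i^{(p)}$ commutes with $F_j$.

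The objects $\iota N$ are generated from $\mathbf 1$ by the inputs $p\ge2$. So (d) reduces to $\operatorname{RHom}(\mathbf 1,F_jM)=0$, which holds by weight. ∎

Substituting into the sequence $0\to P(|i|)\to P(||i)\to\Delta(\varnothing,i)\to0$ at the second wall gives
$$0\to F_i'\iota\xrightarrow{a}F_i\iota\xrightarrow{b}\iota F_i\to0.\tag{2.4}$$
The map $b$ is the unit of $\iota^L\dashv\iota$. Let $\partial$ be the connecting morphism, and put
$$\partial^{(2)}=F_j'\partial\circ\partial\colon\ \Delta(\varnothing,ij)\to\Delta(ji,\varnothing)[2].$$

**Lemma 2.8.** *We have*
$$\partial\circ\iota\tau\circ b=F_i'b\circ F_j\partial\colon\ F_j\iota F_i\to F_i'\iota F_j[1],\tag{2.5}$$
$$\partial^{(2)}\circ\iota\tau=(\kappa-\tau)\circ\partial^{(2)}.\tag{2.6}$$

*Proof.* Compose (2.4) with $F_j$ on the left and on the right. The triple $(F_i'b,\ F_ib\circ\tau,\ \iota\tau\circ b)$ is a morphism from the first sequence to the second. It suffices to check this on $P(|)$. There both paths around the left square are induced by $\tau\pi\colon|i|j\to||ji$, and both paths around the right square by $\tau$. This proves (2.5).

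The cone of the lift of $aF_i$ to the resolutions (2.3) is a resolution of $\Delta(\varnothing,ij)$:
$$P(|ji|)\xrightarrow{(\pi\tau,\,-\pi)}P(|i|j)\oplus P(|j|i)\xrightarrow{(\pi,\ \tau\pi)}P(||ij).$$
Up to a sign independent of the letters, $\partial^{(2)}$ is the projection to its first term. The map $\tau$ on the last term lifts to $(u,v)\mapsto(Qv,\ u+\kappa v)$ on the middle term and to $\kappa-\tau$ on the first. This proves (2.6). ∎

## 3 The categories of polygons

We work with cocomplete DG-categories, continuous functors and their tensor product [7, Chapter 1]. A relative tensor product is the colimit of a bar construction. It preserves quotients, adjunctions between module functors, and semiorthogonal decompositions into submodules. We write $\operatorname{Hom}^*$ for the cohomology of morphism complexes.

Put $\mathcal D_n=D(\mathcal A_n)$ and $\mathbf U=\mathcal D_1$, the latter with the concatenation product. By exactness, the $\mathcal D_n$ form an operad of DG-categories. Our modules are graded by $\mathbb N[I]$ and have a distinguished object $\mathbf 1$, which equivalences are required to preserve.

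### 3.1 Gluing

Write $\otimes_p$ for the tensor product over $\mathbf U$ at the $p$th input.

**Proposition 3.1.** *For $k,n\ge1$, substitution is an equivalence $\Phi\colon\mathcal D_k\otimes_p\mathcal D_n\to\mathcal D_{k+n-1}$.*

*Proof.* Take first $k=2$ and $p=1$. Both sides are generated by the objects $(\jmath v)X$ with $v\in\mathcal D_n$. On $\mathcal D_2$, the functors $\jmath^R$ and $E_i$ commute with the first input. Hence on both sides $\beta$ is invertible, $E_i\jmath=0$ and $\jmath^R((\jmath v)X)=vX$.

In particular $\Phi$ commutes with $\jmath^R$. The mate $\Phi E_i\to E_i\Phi$ is compatible with $\beta$, so it is invertible on $(\jmath v)X$ by induction on $\ell(X)$. By adjunction, $\Phi$ preserves morphisms out of all the generators. It is therefore an equivalence.

Take next $k=p=2$. Both sides are generated by the objects $X\iota w$, and also by the objects $(\iota w)X$, by (2.4). The preceding argument, applied to the first input, shows that $\Phi$ commutes with $E_i'$. It remains to compare the complexes $\operatorname{Hom}(\iota w,(\iota w')X)$.

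For $X=\varnothing$ both are $\operatorname{Hom}(w,w')$. For $X\ne\varnothing$ the complex in the target vanishes by Lemma 2.7(d). The same lemma decomposes $\mathcal D_2$ semiorthogonally into $\iota\mathcal D_1$ and the category generated by the images of the $F_j$. Both parts are stable under the second input, so the complex in the source vanishes too.

Now each planar binary tree with $n$ leaves gives a functor from a tensor product of copies of $\mathcal D_2$ to $\mathcal D_n$. It is an equivalence for the left comb, by the first case. The two cases with $n=2$ show that reassociating a tree preserves this property. So it holds for all trees, and the general statement follows by grafting two trees. ∎

### 3.2 Rotation

Let $S$ be the anti-monoidal autoequivalence $X\mapsto\sigma(X)[\ell(X)]$ of $\mathbf U$. Its square is isomorphic to $X\mapsto X[2\ell(X)]$. Twisting an action by an odd power of $S$ exchanges left and right actions. For Hecke algebras, $S$ is a form of the Zelevinsky involution.

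Let $\overline{\mathcal D}_n$ be the quotient of $\mathcal D_n$ by the images of the $F_j$. It retains the $n$ inputs.

**Lemma 3.2.** *The category $\overline{\mathcal D}_2$ is free on $\mathbf 1$ for each input. The two actions on $\mathbf 1$ are related by $S$, so that $\Delta(\varnothing,X)\simeq\Delta(SX,\varnothing)$ compatibly with products.*

*Proof.* By the semiorthogonal decomposition just used, $\iota\colon\mathbf U\to\overline{\mathcal D}_2$ is an equivalence of modules for the second input. The first input therefore acts through an anti-monoidal endofunctor $S'$ of $\mathbf U$.

The map $\partial$ becomes invertible in the quotient and commutes with dots. Thus $S'(i)=i[-1]$, and $S'$ fixes the dots. By (2.6), it sends $\kappa-\tau$ to $\tau$. The objects $X[-\ell(X)]$ have morphisms in degree zero only, so these values determine $S'$ as a monoidal functor. Hence $S'\simeq S^{-1}$. ∎

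Index the actions on $\mathcal D_n$ by $\mathbb Z/(n+1)$, giving the output the index $0$. We call these indices *sides*.

**Definition 3.3.** A *polygon module* is a category with commuting actions indexed by $\mathbb Z/(n+1)$ which is equivalent to $\mathcal D_n$ with each action twisted by a power of $S$.

Let $L_{p,i}$ be the object obtained from $\mathbf 1$ by acting with $i$ at the side $p$. The weight $i$ part of $\mathcal A_n$ consists of representations of a linear quiver with $n$ vertices in $\mathrm{Pol}$-modules. There $L_{1,i},\dots,L_{n,i}$ are the simple representations of the quiver and $L_{0,i}$ is the projective-injective one, all tensored with $\mathrm{Pol}$.

For $n\ge2$, each *corner* $\operatorname{Hom}^*(L_{p,i},L_{p-1,i})$ is thus free of rank one over $\mathrm{Pol}$. In $\mathcal D_n$ it has degree $1$ between two inputs and degree $0$ otherwise.

**Proposition 3.4.**

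(a) *A cyclic relabelling of a polygon module is a polygon module.*

(b) *The tensor product of two polygon modules along a left and a right action is a polygon module.*

(c) *A polygon module with at least three sides is determined up to equivalence by the degrees of its corners and by which actions are left actions.*

*Proof.* Proposition 3.1 gives
$$\overline{\mathcal D}_2\otimes_1\mathcal D_n\simeq\overline{\mathcal D}_{n+1}\simeq\overline{\mathcal D}_2\otimes_2\mathcal D_n.$$
By Lemma 3.2, the left-hand side is $\mathcal D_n$ with its output twisted by $S$ and placed after the inputs. The right-hand side is $\mathcal D_n$ with its output twisted by $S^{-1}$ and placed before them. This proves (a).

Twisting all sides by $S^{2k}$ gives an equivalent module, through the shift by $2k|\nu|$ in weight $\nu$. The corner degrees determine the exponents of $S$ up to a common constant, and the distinction between left and right determines its parity. This proves (c).

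By (a) and the same observation, we may assume in (b) that the two glued sides are an untwisted input and an untwisted output. Then (b) is Proposition 3.1. ∎

### 3.3 Rigidity

**Proposition 3.5.** *Let $\Phi$ be an autoequivalence of $\mathcal D_n$ as a module for all $n+1$ actions. Suppose that it acts as the identity on $\operatorname{Hom}^*(L_{p,i},L_{p-1,i})$ for all $i$ and $1\le p\le n$. Then $\Phi$ is isomorphic to the identity as a module functor.*

*Proof.* The functor $\Phi$ fixes the standard objects. They generate $\mathcal D_n^{\le0}$ under colimits and extensions, so $\Phi$ is t-exact. Continuous functors $\mathcal D_n\otimes\mathbf U^{\otimes k}\to\mathcal D_n$ that send representables to the heart form an ordinary category. We may therefore work in $\mathcal A_n$, with no higher coherences to check.

We use induction on $n$, the case $n=0$ being trivial. The functor $\Phi$ preserves the image of $\jmath$ and the kernel of $\jmath^R$, since both are generated by standard objects. It thus induces an autoequivalence $\Phi'$ of $\mathcal A_{n-1}$ with $\Phi'\jmath^R\simeq\jmath^R\Phi$ and $\Phi\jmath\simeq\jmath\Phi'$. As $\jmath^R$ commutes with the output and the first $n-1$ inputs, $\Phi'$ satisfies the hypotheses. So $\Phi'\simeq\mathrm{Id}$.

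We obtain isomorphisms $\Phi((\jmath v)X)\simeq(\jmath v)X$, natural in $v$ and $X$. They are also natural for the crossing $\pi\colon\jmath(vi)\to(\jmath v)i$ of the last wall, because this map is adjoint to the identification $vi=\jmath^R((\jmath v)i)$. These morphisms generate the category of representables. Hence $\Phi\simeq\mathrm{Id}$, compatibly with the output and the first $n-1$ inputs.

What remains of the module structure of $\Phi$ is a family of automorphisms $\zeta_i$ of the functors $F_i^{(n)}$, commuting with the other actions. Using the output, it suffices to show that $\zeta_i=1$ on $\jmath v$ for $v=P(|X_1\cdots|X_{n-1})$.

By (2.1), the endomorphism ring of $F_i^{(n)}\jmath v$ is $\operatorname{End}(v)\otimes\mathrm{Pol}$. It does not change when $v$ is replaced by its quotient $\Delta(X_1,\dots,X_{n-1})$. Using the other inputs, we are reduced to $v=\mathbf 1$. There $\zeta_i$ is a unit of $\mathrm{Pol}$, and it equals $1$ by the hypothesis for $p=n$. ∎

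## 4 The surface theorems

### 4.1 Marked surfaces and Fukaya categories

A *marked surface* is a compact oriented surface $\Sigma$ without closed components, with finitely many disjoint boundary intervals called *stops*. We require at least one stop on every boundary circle. We exclude discs with fewer than three stops, whose categories are $\mathcal D_0$ and $\mathcal D_1$. The boundary intervals between stops are *marked intervals*.

An *arc* is an embedded interval with ends on marked intervals, not isotopic into one of them. Isotopies may move the ends along marked intervals. An *arc system* is a collection of disjoint nonisotopic arcs that contains the stops and cuts $\Sigma$ into polygons. The poset of isotopy classes of arc systems is contractible [10]; see also [9, Section 3].

Fix a framing, that is, a nowhere vanishing vector field $\eta$. A *grading* of an arc is a homotopy class of paths from $\eta$ to its tangent line. The gradings form a $\mathbb Z$-torsor, and each of them orients the arc. A side of a polygon is *positive* if this orientation agrees with that of the boundary of the polygon.

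Let $\operatorname{Mod}(\Sigma)$ be the group of mapping classes fixing the boundary pointwise. Let $\operatorname{Mod}(\Sigma,\eta)$ be the stabilizer of the homotopy class of $\eta$ relative to the boundary.

Grade the stops and the marked intervals, and order the marked intervals. Every arc then has a first end. We grade each interior arc so that its intersection index with the boundary at that end is zero. This rule is invariant under $\operatorname{Mod}(\Sigma,\eta)$.

We use the following facts from [9, Sections 3 and 4].

**(F1)** An arc system $A$ defines a minimal $A_\infty$-category $\mathcal F_A(\Sigma)$ whose objects are its arcs. Its morphisms have a basis consisting of identities and oriented paths in marked intervals. The product is concatenation up to sign, and is zero for paths that cannot be concatenated. All signs depend only on parities of degrees. For $A'\subset A$, the inclusion $\mathcal F_{A'}\subset\mathcal F_A$ is a Morita equivalence.

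**(F2)** For a polygon $\Pi$ with $n+1$ sides, the degrees of the corners add up to $n-1$. A corner is odd exactly when its two sides have the same sign. The category $D(\mathcal F(\Pi))$ is that of a linear quiver with $n$ vertices, the sides being shifts of the simple representations and of the projective-injective one.

**(F3)** Up to Morita equivalence, $\mathcal F_A(\Sigma)$ is the homotopy colimit obtained by gluing the $\mathcal F(\Pi)$ along their common sides.

**(F4)** Arcs are objects with local endomorphism rings. Nonisotopic arcs are nonisomorphic, even up to shift.

### 4.2 Marked modules

Number the sides of a polygon $\Pi$ cyclically, so that corners run from side $p$ to side $p-1$. By Proposition 3.4(a), the starting point does not matter.

**Definition 4.1.** A *marked module* for $\Pi$ is a polygon module $\mathcal M$, with left actions exactly at the positive sides, together with the following data for each $i\in I$:

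- an equivalence from $D(\mathcal F(\Pi)\otimes\mathrm{Pol})$ to the weight $i$ part $\mathcal M_i$;
- for each side $p$, an isomorphism from its image to $L_{p,i}$, compatible with the actions of $\mathrm{Pol}$.

**Proposition 4.2.**

(a) *Marked modules for $\Pi$ exist.*

(b) *Any two are related by an equivalence compatible with the markings, unique up to isomorphism.*

(c) *If a diagonal cuts $\Pi$ into two polygons, the tensor product over $\mathbf U$ of marked modules for them is a marked module for $\Pi$.*

*Proof.* By (F2), we can twist the sides of $\mathcal D_n$ so as to obtain the required corner degrees and left actions. The same fact supplies a marking. This proves (a).

In (b), the underlying modules are equivalent by Proposition 3.4(c). So consider two markings of one module. For each $i$ they differ by an autoequivalence $\Psi$ of $D(\mathcal F(\Pi)\otimes\mathrm{Pol})$ fixing each side with its action of $\mathrm{Pol}$.

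After suitable shifts, the sides $1,\dots,n$ are generators with morphisms in degree zero only. Thus $\Psi$ is determined by the units by which it multiplies the corners between them. These corners form a chain, so rescaling the sides gives $\Psi\simeq\mathrm{Id}$. The two markings therefore differ only in their isomorphisms at the sides, by units $u_{p,i}\in\mathrm{Pol}^\times$.

For fixed $p$, these units define a monoidal automorphism of the identity functor of $\mathbf U$. Indeed, they are scalars in the KLR version, and $u\otimes u$ commutes with $\tau$ in the Hecke versions. Use these automorphisms to change the module structure of the identity functor of $\mathcal M$. The result carries one marking to the other. Uniqueness is Proposition 3.5.

For (c), the product is a polygon module by Proposition 3.4(b). The weight zero parts of $\mathbf U$ and of all polygon modules are $D(\Bbbk)$. So in weight $i$ the bar construction of $\mathcal M$ and $\mathcal M'$ has terms $\mathcal M_i\oplus\mathbf U_i^{\oplus k}\oplus\mathcal M_i'$. It computes the pushout of $\mathcal M_i$ and $\mathcal M_i'$ over $\mathbf U_i=D(\mathrm{Pol})$. The markings glue by (F3) and (F1). ∎

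### 4.3 The category $\mathcal C(\Sigma)$

If $\mathcal M$ has commuting left and right actions of $\mathbf U$, their *contraction* is $\mathbf U\otimes_{\mathbf U\otimes\mathbf U^{\mathrm{rev}}}\mathcal M$. When the actions are on different tensor factors, this is the tensor product over $\mathbf U$.

**Definition 4.3.** Choose a marked module for each polygon of an arc system $A$. Each interior arc occurs once as a positive side and once as a negative side. Let $\mathcal C_A(\Sigma)$ be the tensor product of the chosen modules, contracted along all interior arcs.

All actions preserve compact objects, by (2.3). Hence $\mathcal C_A(\Sigma)$ is compactly generated.

**Theorem 4.4.**

(a) *The categories $\mathcal C_A(\Sigma)$, with their actions at the stops, are related by a transitive system of equivalences, canonical up to isomorphism. We denote them by $\mathcal C(\Sigma)$.*

(b) *Suppose that a framed marked surface $\Sigma'$ is obtained from $\Sigma$ by identifying two stops, compatibly with their gradings. Then $\mathcal C(\Sigma')$ is the contraction of $\mathcal C(\Sigma)$ along these stops.*

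(c) *For $i\in I$ there are equivalences $\mathcal C_A(\Sigma)_i\simeq D(\mathcal F_A(\Sigma)\otimes\mathrm{Pol})$, compatible with changes of $A$.*

*Proof.* For fixed $A$, Proposition 4.2(b) gives a transitive system of equivalences between the categories obtained from different marked modules.

Let $A'\subset A$. The arcs of $A\setminus A'$ are diagonals of the polygons of $A'$. Contracting them first gives marked modules for $A'$, by Proposition 4.2(c). This yields an equivalence $\mathcal C_A\simeq\mathcal C_{A'}$.

Equivalences compatible with markings glue to equivalences compatible with markings. So this equivalence does not depend on the chosen modules. Since contractions can be performed in stages, these equivalences compose correctly along chains $A''\subset A'\subset A$.

We have obtained a functor from the poset of arc systems to the groupoid of modules and isomorphism classes of equivalences. The poset is connected and simply connected, which proves (a).

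Changing the grading of an interior arc twists its two actions by the same power of $S$. This does not change their contraction up to equivalence. Part (b) follows by using the arc system of $\Sigma'$ induced by one of $\Sigma$.

In weight $i$, contraction is the coequalizer of the two functors from $D(\mathrm{Pol})$, as in the proof of Proposition 4.2(c). So (F3) gives the equivalence in (c). It is compatible with removing arcs by the construction of the glued markings. ∎

### 4.4 The action of the mapping class group

Put $\mathcal M^{\mathrm{per}}=\mathcal M\otimes D(\Bbbk[t^{\pm1}])$, where $\deg t=2$.

**Theorem 4.5.** *The group $\operatorname{Mod}(\Sigma,\eta)$ acts faithfully on $\mathcal C(\Sigma)$, and $\operatorname{Mod}(\Sigma)$ acts faithfully on $\mathcal C(\Sigma)^{\mathrm{per}}$. These actions preserve weights and commute with the actions of $\mathbf U$ at the stops.*

*Proof.* A mapping class $\phi$ identifies the polygons of $A$, graded using $\eta$, with those of $\phi A$, graded using $\phi_*\eta$. Using the same marked modules for both gives
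$$\mathcal C_A(\Sigma,\eta)\simeq\mathcal C_{\phi A}(\Sigma,\phi_*\eta).$$
These equivalences respect composition and removal of arcs. With Theorem 4.4(a), they define the action of $\operatorname{Mod}(\Sigma,\eta)$.

Now let $\eta'$ be a framing equal to $\eta$ on the boundary. It gives the arcs the same orientations. In each polygon, the corner degrees therefore change by even numbers with sum zero. By (F1), a marked module for $\eta$ becomes one for $\eta'$ after twisting each side $p$ by $X\mapsto X[2k_p\ell(X)]$, for suitable integers $k_p$. Powers of $t$ identify the periodic versions of the two modules.

The $k_p$ are determined up to a common constant $k$. The canonical equivalence between the modules given by two choices is the shift by $2k|\nu|$ in weight $\nu$. On the periodic versions, $t^{k|\nu|}$ identifies this shift with the identity. So the identification is independent of the constant, and it is transitive in the framing.

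It also commutes with gluing two polygons, because we can choose both constants so that $k_p=0$ on the glued side. Thus $\mathcal C(\Sigma)^{\mathrm{per}}$ depends only on the boundary values of $\eta$, canonically up to isomorphism. This gives the action of $\operatorname{Mod}(\Sigma)$.

By Theorem 4.4(c), each arc $\gamma$ defines an object $\gamma\otimes\mathrm{Pol}$ of weight $i$, and $\phi$ sends it to $\phi\gamma\otimes\mathrm{Pol}$. Suppose that $\phi$ acts trivially. Specializing $x=1$, we find that $\gamma$ and $\phi\gamma$ are isomorphic in the periodic Fukaya category.

Decompose an isomorphism and its inverse by degree. This writes the identity of $\gamma$ as a finite sum of maps factoring through even shifts of $\phi\gamma$. By (F4), one summand is invertible, and $\phi\gamma$ is isotopic to $\gamma$. A mapping class that fixes every arc and the boundary is trivial, by the Alexander method. ∎

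### 4.5 The Grothendieck group

Let $\Sigma$ be connected with $e$ stops, and put $r=e-\chi(\Sigma)$.

In the KLR version, let $\mathfrak n$ be the positive part of the Kac–Moody algebra over $\mathbb Q$, and let $N$ be its formal group. The $N$-local systems on $\Sigma$ trivialized along the stops form a space isomorphic to $N^r$. Let $V(\Sigma)\simeq U(\mathfrak n)^{\otimes r}$ be its space of distributions. It is a representation of $\operatorname{Mod}(\Sigma)$. We write $K_0$ for the rational Grothendieck group of compact objects.

**Theorem 4.6.**

(a) *If $e\ge2$, then $\mathcal C(\Sigma)_\nu$ has a finite semiorthogonal decomposition with components $D(R(\nu_1)\otimes\dots\otimes R(\nu_r))$, where $\nu_1+\dots+\nu_r=\nu$.*

(b) *In the KLR version, $V(\Sigma)$ embeds in $K_0(\mathcal C(\Sigma))$ and in $K_0(\mathcal C(\Sigma)^{\mathrm{per}})$, equivariantly for the actions of Theorem 4.5.*

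*Proof.* (a) Present $\Sigma$ as a simple branched cover of degree $e$ of a disc with one stop. There are $r$ branch points. Join them to the marked interval by disjoint paths, numbered in order. Their lifts through the ramification points are arcs $\gamma_1,\dots,\gamma_r$.

These arcs cut $\Sigma$ into $e$ polygons, each with one stop. Along each polygon their numbers are strictly monotone. Bigons may occur, but they contribute $\mathcal D_1$, which is the unit for contraction. Take the stop as the output of each polygon, and give a letter on $\gamma_k$ the height $k$.

Crossing a wall changes the total height strictly, always in the same direction. So total height defines a semiorthogonal decomposition of each $\mathcal D_n$, whose components add up to $\mathbf U^{\otimes n}$ through the standard objects. It likewise decomposes each term of the bar construction defining $\mathcal C(\Sigma)$.

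By (2.2), the face and degeneracy maps preserve the components. The decomposition therefore passes to the colimit. Its components add up to the contraction of the free module $\mathbf U^{\otimes2r}$, which is $\mathbf U^{\otimes r}$.

(b) By [12, 19], the classes of the letters satisfy the Serre relations. So $\mathfrak n$ acts on $K_0$ of a polygon module at each side. We let its generator $f_i$ act by the class of $i$ at a positive side, and by minus that class at a negative side.

In $\mathcal D_n$ we have $[L_{0,i}]=\sum_{p\ge1}[L_{p,i}]$. Thus the diagonal copy of $\mathfrak n$ kills $[\mathbf 1]$, and twisting by $S$ preserves this property. We get a unique module map $V(\Pi)\to K_0(\mathcal M)$ sending the delta distribution to $[\mathbf 1]$, since $V(\Pi)$ is the space of distributions on $N^{n+1}/N$.

Gluing local systems identifies $V(\Sigma)$ with the coinvariants of $\bigotimes_\Pi V(\Pi)$ under one copy of $\mathfrak n$ for each interior arc. This gives a map $V(\Sigma)\to K_0(\mathcal C_A(\Sigma))$. By uniqueness for polygons, it commutes with removal of arcs and, in the periodic case, with changes of framing. It is therefore equivariant.

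For $e\ge2$, part (a) identifies it with the usual map $U(\mathfrak n)^{\otimes r}\to K_0(\mathbf U^{\otimes r})$. This map is injective by the categorification theorem of [12], because pairing with the graded simple modules detects the indecomposable graded projectives. That pairing is also defined in the periodic case.

For $e=1$, glue a triangle to the stop to obtain $\Sigma^+$. The inclusion $V(\Sigma)\subset V(\Sigma^+)$ is compatible with $\iota\colon\mathcal C(\Sigma)\to\mathcal C(\Sigma^+)$, so injectivity follows from the case $e=2$. ∎

## 5 The DG-enhanced algebras

The DG-enhanced algebra $\mathcal R(\nu)$ of [15, 18] is obtained from $R(\nu)$ by adding an odd generator $\theta$. It commutes with the idempotents, the dots and the $\tau_k$ for $k>1$, and satisfies
$$\theta^2=0,\qquad\tau_1\theta\tau_1\theta+\theta\tau_1\theta\tau_1=\kappa\,\theta\tau_1\theta.\tag{5.1}$$
This covers the KLR, degenerate and $q$-versions. We take the differential to be zero.

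Suppose that a stop of $\Sigma$ is alone on its boundary circle. Grade it so that it gives a right action $w\mapsto wX$ on $\mathcal W=\mathcal C(\Sigma)$, with functors $F_i\dashv E_i$. Let $d$ be the degree of the path running once along the marked interval of that circle. It is odd.

**Theorem 5.1.**

(a) *There are exact triangles of functors on $\mathcal W$*
$$\delta_{ij}\,\mathrm{Id}\otimes\mathrm{Pol}\,[-d-1]\longrightarrow F_jE_i\oplus\delta_{ij}\,\mathrm{Id}\otimes\mathrm{Pol}\xrightarrow{\ \beta\ }E_iF_j.$$

(b) *There is an isomorphism of graded algebras, with $\deg\theta=d$,*
$$\mathcal R(\nu)\simeq\bigoplus_{X,Y\text{ of weight }\nu}\operatorname{Hom}^*_{\mathcal W}(\mathbf 1Y,\mathbf 1X).$$

Part (a) has the form of the commutator relation of the 2-Verma modules of [18]. Here it holds on the whole category of the surface.

*Proof.* Glue a triangle to the stop, and let $\mathcal Z=\mathcal D_2\otimes_2\mathcal W=\mathcal C(\Sigma^+)$. The boundary circle now has two stops, with actions $F'$ and $F$. The adjunction $\iota^L\dashv\iota$, the triangle (2.4) and Lemma 2.8 pass to $\mathcal Z$. Since $\iota^L$ commutes with $F_i$, we have $E_i\iota\simeq\iota E_i$.

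There is a second triangle in $\Sigma^+$ containing the two stops, namely the one along the other marked interval. By Theorem 4.4, it gives a second expression of $\mathcal Z$ as $\mathcal D_2\otimes_2\mathcal W'$. In this expression $F$ is the first input and $F'$ is the output, each twisted by an odd power of $S$. Lemma 2.7 now gives three facts about $\mathcal Z$.

1. The map $\beta$ for $F$ is invertible. Replacing $\tau$ by $\kappa-\tau$ changes $\beta$ only by a triangular automorphism.
2. The cone of $F_j'E_i\to E_iF_j'$ is a shift of $\delta_{ij}\,\mathrm{Id}\otimes\mathrm{Pol}$.
3. Crossing the wall gives maps $a_Y^*\colon\mathbf 1Y\to Y\mathbf 1$ of even degree, natural in $Y$. Composition with $a_Y^*$ identifies $\operatorname{Hom}_{\mathcal U}(Y,X)$ with $\operatorname{Hom}^*(\mathbf 1Y,X\mathbf 1)$.

For (3), note that the functor $\mathcal D_2\to\mathcal Z$ commutes with the right adjoints of the first input and is an equivalence in weight zero. So these morphisms can be computed in $\mathcal D_2$. The map $a_i^*$ is the corner along the other marked interval and has degree $d+1$. The shift in (2) is therefore $[-d-1]$.

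Apply $\iota^LE_i$ to (2.4) for the letter $j$. By (1), the second map becomes $\beta$ on $\mathcal W$. Since $\iota^LF_j'=0$, fact (2) identifies the first term:
$$K_{ij}=\iota^LE_iF_j'\iota\simeq\delta_{ij}\,\mathrm{Id}\otimes\mathrm{Pol}\,[-d-1].$$
This proves (a). We prove (b) in three steps.

*The floating dot.* The paths corresponding to $a$ and $a_i^*$ cannot be concatenated. So $aa_i^*=0$ by Theorem 4.4(c) and (F1). By (2.4) and adjunction, there is an element $\theta\in\operatorname{End}^d_{\mathcal W}(\mathbf 1i)$ with
$$\partial\circ\iota\theta\circ b=a_i^*.\tag{5.2}$$
By (F1), $\operatorname{End}^*(\mathbf 1i)=\mathrm{Pol}\oplus\mathrm{Pol}\,\theta$, where $\theta$ commutes with dots and $\theta^2=0$. Applying the action defines $\theta$ on every nonempty word. It commutes with the other dots and with $\tau_k$ for $k>1$.

*A basis.* Put $K=K_{ii}$, and consider
$$\psi\colon\ F_jK=\iota^LF_jE_iF_i'\iota\xrightarrow{\hat\tau}\iota^LE_iF_i'F_j\iota\xrightarrow{b}KF_j.$$
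The first map is invertible by (1). The fibre of the second is $\iota^LE_iF_i'F_j'\iota$, which vanishes by (2). So $\psi$ is an isomorphism, and it commutes with the dots on $F_i'$. By (2.5), the connecting morphism $E_iF_i\to K[1]$ intertwines $\psi$ with
$$E_i\tau\circ\hat\tau F_i\colon\ F_jE_iF_i\to E_iF_iF_j.$$

For $w=\mathbf 1X$ with $\ell(X)=k$, put
$$\omega_X=\tau_k\cdots\tau_1\theta\tau_1\cdots\tau_k\in\operatorname{End}^d(wi).$$
The displayed map sends the adjoint of $\omega_X$ to that of $\omega_{Xj}$. Starting from (5.2), induction shows that the dotted adjoints of $\omega_X$ identify $w\otimes\mathrm{Pol}\,[-d]$ with $Kw[1]$. Thus the triangle in (a) splits on $w$:
$$E_iF_jw\simeq F_jE_iw\oplus\delta_{ij}\,w\otimes(\mathrm{Pol}\oplus\mathrm{Pol}\,\omega_X).$$
Iterating, for $\ell(X)=n$ we obtain
$$\operatorname{Hom}^*(\mathbf 1Yi,\mathbf 1X)=\bigoplus_{X=AiB}(\mathrm{Pol}\oplus\mathrm{Pol}\,\omega_A)\,\tau_{\ell(A)+1}\cdots\tau_{n-1}\otimes\operatorname{Hom}^*(\mathbf 1Y,\mathbf 1AB).\tag{5.3}$$
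Regard $\theta,\tau_1,\dots,\tau_{n-1}$ as Coxeter generators of type $B_n$. The words in (5.3) are reduced expressions for the minimal representatives of $B_n/B_{n-1}$. So we get a basis consisting of one reduced word for each signed permutation compatible with the letters, with a monomial dot on each strand.

*The relation.* Let $X$ and $Y$ have length two, and put $\xi=\theta\tau\theta$. For $f\in\operatorname{Hom}^*(\mathbf 1Y,\mathbf 1X)$ define
$$\Lambda(f)=\partial^{(2)}\circ\iota f\circ b\circ Fb\ \in\operatorname{Hom}^*_{\mathcal Z}(\mathbf 1Y,\sigma(X)\mathbf 1).$$
Naturality, (2.5) and (5.2) give
$$\Lambda(\xi)=\pm F'(\partial\circ\iota\theta)\circ(\partial\circ\iota\tau\circ b)\circ F(\iota\theta\circ b)=\pm F'a^*\circ Fa^*=\pm a_Y^*,$$
with a sign independent of the letters. For a morphism $g$ of $\mathcal U$ we have $\Lambda(fg)=\Lambda(f)g$, and $\Lambda(gf)=\sigma(g)\Lambda(f)$ by (2.6).

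Since $d\ne0$, formula (5.3) shows that every element of degree $2d$ has the form $g\xi$. Hence $\Lambda$ is injective in that degree, by (3). Naturality of $a^*$ gives $\Lambda(\tau\xi)=\Lambda(\xi(\kappa-\tau))$. Therefore $\tau\xi=\xi(\kappa-\tau)$, which is the second relation in (5.1).

We have constructed a homomorphism from $\mathcal R(\nu)$ to the algebra in (b). In $\mathcal R(\nu)$, the braid relations of type $B$ hold up to sign and shorter words. Squares of generators are combinations of shorter words, and dots slide modulo shorter words. So the dotted reduced words obtained from (5.3) span $\mathcal R(\nu)$. Their images form a basis, and the homomorphism is an isomorphism. ∎
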